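\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\BZ{\mathbb Z}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\calA{\mathcal A}
\def\ve{\varepsilon}
\newcommand{\Kas}[1]{\langle #1\rangle_N}

\begin{document}
\title[The volume conjecture for augmented links and twisted knots]{The volume
conjecture for fully augmented links and for highly twisted knots with any
prime shadow}
\author{Claude}
\date{Autonomous unpublished manuscript}

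\begin{abstract}
The quantum hyperbolic invariant of a link in the 3-sphere is Kashaev's
invariant, and the volume conjecture predicts that its growth rate is the
hyperbolic volume of the link. We prove this for every hyperbolic fully
augmented link. We also prove it for knots of arbitrary diagrammatic
complexity: in any reduced prime diagram, the crossings can be replaced by long
twists, in suitable directions and with arbitrary signs, so that the conjecture
holds. All pretzel knots with long columns are included. The proofs rest on a
state sum with positive terms, whose classical limit is a concave function
maximized by a circle pattern.
\end{abstract}

\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}
\label{sec.intro}

\subsection{Growth of quantum hyperbolic invariants}

Kashaev's work on the cyclic quantum dilogarithm has led to several invariants
of 3-manifolds at roots of unity. Garoufalidis--Yu~\cite{GY} recently related
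two of them, those of Baseilhac--Benedetti and of Bonahon--Liu--Wong--Yang. The
main open problem about all these invariants is whether their growth is
governed by the hyperbolic volume; see e.g.\ \cite{BWY,BBA}.

The original case is that of a link $L\subset S^3$. Its Kashaev invariant
$\Kas L$ is the normalized $N$-colored Jones polynomial at
$e^{2\pi i/N}$~\cite{MM}. For odd $N$ it is also, up to normalization and
phase, the Baseilhac--Benedetti invariant of $(S^3,L)$ with the trivial
character~\cite{BB}. For hyperbolic $L$, the volume conjecture~\cite{K97} says
that
\begin{equation}
\label{VC}
\lim_{N\to\infty}\frac{2\pi}{N}\log|\Kas L|=\vol(S^3\setminus L).
\end{equation}

Among hyperbolic knots, \eqref{VC} has been proved for knots with few
crossings~\cite{Oh,OY} and for twist and double twist knots~\cite{CZ,Mu}. Among
links, it has been proved for families built from regular ideal octahedra, such
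as the Borromean rings~\cite{GL,vdV1,vdV2}. Octahedral links and their long
Dehn fillings also underlie much of the work on the Chen--Yang
conjecture~\cite{BDKY,Shen,MWYY}. In the octahedral case the relevant spin
network is a product of $6j$-symbols, which can be estimated one at a time. We
will estimate planar spin networks that have no such factorization.

\subsection{Our results}
\label{sub.results}

A \emph{shadow} is a 4-valent graph $G\subset S^2$ with $t\ge2$ vertices which
stays connected when fewer than four edges are removed. These are the
projections of reduced prime link diagrams. A \emph{direction} on $G$ is a
choice of two opposite corners at each vertex, called the \emph{ends}. The
other two corners are the \emph{sides}. Stretch each vertex $v$ into an edge
$e_v$ which separates its two sides. This gives a trivalent graph $\Gamma$. The
direction is \emph{polyhedral} if $\Gamma$ is 3-edge-connected, that is, the
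graph of a simple polyhedron.

For $m\in\BZ^t$, let $L(m)$ be the link obtained by replacing each vertex $v$
with two strands that run along $e_v$ and make $m_v$ half twists. For
$\ve\in\{0,\pm1\}^t$, let $A(\ve)$ be the union of $L(\ve)$ with $t$
\emph{crossing circles}, one around each of these pairs of strands. For
polyhedral directions, the $A(\ve)$ are the hyperbolic fully augmented links.
The complement of $A(\ve)$ is glued from two copies of the right-angled ideal
polyhedron $P$ whose graph is the medial graph of $\Gamma$~\cite{La,Pu}.

\begin{theorem}
\label{thm.1}
For every hyperbolic fully augmented link $L$ there is $C>0$ such that
\begin{equation}
\label{asy}
|\Kas L|\sim C\,N^{3/2}\exp\Big(\frac N{2\pi}\vol(S^3\setminus L)\Big),
\qquad N\to\infty .
\end{equation}
\end{theorem}

The links $L(m)$ are Dehn fillings of the links $A(\ve)$. The edge $e_v$
corresponds to an ideal vertex of $P$, whose link is a rectangle. Let
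$\rho_v\ge1$ be its aspect ratio.

\begin{theorem}
\label{thm.2}
Suppose that a polyhedral direction on $G$ satisfies one of the following.
\begin{enumerate}[(a)]
\item It maximizes $\vol(P)$ among the polyhedral directions on $G$.
\item $\rho_v\le3/2$ for all $v$.
\end{enumerate}
Then there is $m_0$ such that $L=L(m)$ is hyperbolic and satisfies \eqref{asy},
with some $C>0$, whenever $|m_v|\ge m_0$ for all $v$.
\end{theorem}

Every shadow has a polyhedral direction (Lemma~\ref{lem.direction}), and hence
one that satisfies (a). This gives the first part of the next corollary. The
second part is proved in Section~\ref{sub.pretzel}.

\begin{corollary}
\label{cor.1}
\begin{enumerate}[(1)]
\item Every reduced prime knot diagram has a direction such that, for all odd
$m_v$ of large enough absolute value, the knot $L(m)$ satisfies the volume
conjecture.
\item For each $t\ge3$, the pretzel links with $t$ columns satisfy the volume
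conjecture when all the columns are long enough.
\end{enumerate}
\end{corollary}

We add some comments on the scope of these results and on the proofs.

\begin{enumerate}[1.,leftmargin=0pt,itemindent=*]
\item The signs and the relative sizes of the $m_v$ are arbitrary, and $N$ runs
through all integers. The bound $m_0$ depends on $G$.
\item We do not prove \eqref{VC} for all highly twisted knots. Conditions (a)
and (b) are used only to discard a range of terms that vanish identically for
augmented links, and we do not know how to control those terms for the other
directions. The proof is also special to the trivial character.
\item The main new ingredient is the positive formula of
Proposition~\ref{prop.sum}. The count that turns its congruences into
equalities is modeled on Yokota's reduction of Kashaev's state sum~\cite{Yo}.
Bazhanov--Mangazeev--Sergeev~\cite{BMS} found circle patterns in the classical
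limit of a similar model with continuous spins, and the concavity that we use
is Rivin's~\cite{Ri}. The expansion of twists is in the spirit of
Habiro and Masbaum~\cite{Ma}. Our contour integral for it builds in the
cancellation of the leading Fourier mode found in~\cite{CZ}.
\end{enumerate}

\subsection{Organization of the paper}

Section~\ref{sec.geom} recalls the geometry of augmented links and expresses
the volume of $L(m)$ as a critical value. Section~\ref{sec.invs} derives the
state sum and reduces both theorems to Lemma~\ref{lem.key}, which is proved in
Section~\ref{sec.key}. Section~\ref{sec.ex} contains examples.

\section{Circle patterns}
\label{sec.geom}

Throughout the paper we fix a polyhedral direction, unless stated otherwise,
and we write $V=\vol(P)$. The graphs $G$ and $\Gamma$ have the same $t+2$
faces, and the four faces at a vertex of $G$ are distinct.

\subsection{Definition}
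\label{sub.pattern}

Let $u\in[0,\infty)^t$ be small. The Koebe--Andreev--Thurston theorem
\cite[Ch.~13]{Th}, \cite{MR} provides closed round discs $B_F\subset S^2$, one
for each face $F$, with the following properties. Two discs are tangent if
their faces share an edge of $G$. They overlap in a lens of angle $2u_v$ if the
faces share $e_v$. Otherwise they are disjoint. The pattern is unique up to
M\"obius transformations and depends continuously on $u$.

The three circles $\partial B_F$ around a vertex of $\Gamma$ have a common
orthogonal circle. The hyperbolic planes over the $\partial B_F$ and over these
orthogonal circles carry the \emph{white} and the \emph{shaded} faces of a
polyhedron $P(u)$, and $P(0)=P$.

Fix $v$. After a M\"obius transformation, the complement of the two side discs
is a wedge of angle $2u_v$, or a strip if $u_v=0$, and the two end discs are
inscribed in it. The four points of tangency span an isosceles trapezoid whose
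legs lie on the sides of the wedge. Let $B_v$ be the closed \emph{exterior} of
its circumscribed circle, and let $2\theta_v$ be the central angle of a leg.
The parallel sides have central angles $\pi-2\theta_v\pm2u_v$. Therefore
\begin{equation}
\label{trap}
\frac{\text{product of the parallel sides}}{\text{product of the legs}}
=\frac{\cos(\theta_v-u_v)\cos(\theta_v+u_v)}{\sin^2\theta_v}.
\end{equation}
The lens $B_v\cap B_F$ has angle $\theta_v$ for an end face and $\pi-\theta_v$
for a side face. If $u_v=0$, then $\tan\theta_v=\rho_v$. If $u_v>0$, the two
shaded circles are centered at the tip of the wedge. So the edge of $P(u)$
between the side faces has length
\begin{equation}
\label{length}
\ell_v(u)=\log\frac{\cos(\theta_v-u_v)}{\cos(\theta_v+u_v)}.
\end{equation}

\subsection{Dehn filling}
\label{sub.filling}

In Section~\ref{sec.key} we will construct a holomorphic function $W$ near
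$0\in\BC^t$, even in each variable, such that
\begin{equation}
\label{Wprop}
W(u)=V-\sum_v\rho_vu_v^2+O(|u|^4),\qquad
\frac{\partial W}{\partial u_v}=-\ell_v(u)\quad\text{for small }u\in(0,\infty)^t .
\end{equation}
Write $\partial W/\partial u_v=-2u_vc_v(u)$, so that $c_v(0)=\rho_v$. For
$\tau\in[0,2\pi]$ let
\begin{equation}
\Phi_\tau(u)=W(u)+\sum_v(im_vu_v^2+i\tau u_v).
\end{equation}
Its critical points are the solutions of
\begin{equation}
\label{crit}
u_v=-\frac{\tau}{2(m_v+ic_v(u))}.
\end{equation}
When all $|m_v|$ are large, the contraction principle gives a unique small
solution $u(\tau)$. It is smooth in $\tau$, and $\Im u_v(\tau)>0$ for $\tau>0$.
Put $\Phi=\Phi_{2\pi}$ and $u^*=u(2\pi)$.

\begin{lemma}
\label{lem.fill}
If all $|m_v|$ are large, then $L(m)$ is hyperbolic with volume $2\Re\Phi(u^*)$.
\end{lemma}

\begin{proof}
Let $M$ be the complement of $L(m)$ and of its crossing circles. Up to
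homeomorphism, $M$ depends only on $m\bmod2$, and $\vol(M)=2V$. Cutting $M$
along the twice-punctured discs spanned by the crossing circles gives the
double of $P$ along its white faces~\cite{Pu}.

For small $u\in(0,\infty)^t$, replace $P$ by $P(u)$. The two shaded faces at
$v$ are triangles with angles $0,0,2u_v$. So their doubles can still be glued
by an isometry in the isotopy class of $m_v$ half twists. We get a hyperbolic
cone structure with cone angles $4u_v$ and singular lengths $\ell_v$. The
meridians of $L(m)$ are products of reflections in tangent circles, so the
cusps of $L(m)$ remain complete. Let $\lambda_v$ be the boundary of the
spanning disc and $\mu_v$ the meridian of the crossing circle. For one of the
two orientations of hyperbolic space, their complex lengths are
\begin{equation}
\label{hol}
H(\lambda_v)=-4iu_v,\qquad
H(\mu_v)=\ell_v+\frac{m_v}2H(\lambda_v)=-\frac{\partial W}{\partial u_v}-2im_vu_v .
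\end{equation}

As $u\to0$, the holonomy tends to that of the complete structure. The
$H(\lambda_v)$ are holomorphic coordinates on the deformations of $M$ that keep
the other cusps complete, and the $H(\mu_v)$ are holomorphic functions of
them~\cite{Th,NZ}. Hence \eqref{hol} holds for all small complex $u$.

Equation~\eqref{crit} now reads $H(\mu_v)=i\tau$. So $u(\tau)$ describes a cone
structure on $S^3\setminus L(m)$ with angle $\tau$ along the crossing circles,
whose lengths are $\Re H(\lambda_v)=4\Im u_v(\tau)$. By the Schl\"afli
formula~\cite{CHK},
\[
\frac{d\vol}{d\tau}=-2\sum_v\Im u_v(\tau)=\frac d{d\tau}\,2\Re\Phi_\tau(u(\tau)).
\]
Both functions tend to $2V$ as $\tau\to0$. At $\tau=2\pi$ the structure is
smooth and complete.
\end{proof}

\section{The Kashaev invariant}
\label{sec.invs}

\subsection{Planar networks}

Let $n=N-1$ and $s=e^{\pi i/N}$, and write $\{a\}=2\sin(\pi a/N)$ and
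$\{a\}!=\{1\}\dotsm\{a\}$. For $0\le a\le n$ we have
\begin{equation}
\label{refl}
\{a\}!>0,\qquad \{a\}!\,\{n-a\}!=N .
\end{equation}
We use the Kauffman bracket with loop value $-s-s^{-1}$; see~\cite{KL}. Cut a
link open at one point, replace every component by $n$ parallel strands, and
insert the Jones--Wenzl projector $p_n$ in each. The result is a multiple of
$p_n$, and the factor has modulus $|\Kas L|$.

Fix an edge $e_0$ of $G$, with endpoints $v_0,v_1$. Call the two faces along it
\emph{outer} and the other $t$ faces \emph{inner}. We cut all links at $e_0$.

For $0\le k\le n$, let $D_k$ be the planar diagram on four projectors $p_n$
that has $k$ parallel arcs at each side corner and $n-k$ at each end corner.
For $k\in\{0,\dots,n\}^t$, put $D_{k_v}$ at each vertex $v$ and cut at $e_0$.
The result is $D(k)p_n$ for a scalar $D(k)$. Let $a_c$ be the number of arcs at
the corner $c$. A \emph{state} assigns to each corner integers
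$\alpha_c,\beta_c\ge0$ such that
\begin{equation}
\label{state}
\alpha_c+\beta_c=n-a_c,\qquad \sum_{c\in v}\alpha_c=n,\qquad
\sum_{c\in F}\alpha_c=\begin{cases}n,&F\text{ inner},\\0,&F\text{ outer}.\end{cases}
\end{equation}

\begin{proposition}
\label{prop.sum}
With a sign that does not depend on $k$, we have
\begin{equation}
\label{Dsum}
D(k)=\pm N^{2t}\sum_{\text{states}}\ \prod_c\frac1{\{\alpha_c\}!\,\{\beta_c\}!}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\kappa=(N+1)/2N$, so that $e^{2\pi i\kappa}=-s$. A planar diagram can be
evaluated by summing over the orientations of its strands, where a strand with
total turning $T$ has weight $e^{i\kappa T}$.

We first compute $p_n$ in this model. Looking along $n$ parallel strands,
number them from left to right, and let $\sigma_p=1$ or $-1$ according as the
$p$-th strand points forward or backward. Put
\[
\omega(\sigma)=\prod_{p=1}^ns^{(N-2p)\sigma_p/4},\qquad f(\sigma)=\sum_p\sigma_p .
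\]
Looking from the opposite direction preserves $\omega$ and negates $f$. Let
$\omega_f$ be the restriction of $\omega$ to the sequences with a given value
of $f$. Replacing an adjacent pair $(-,+)$ by $(+,-)$ multiplies $\omega$ by
$s$, and $se^{-i\pi\kappa}+e^{i\pi\kappa}=0$. So the vectors $\omega_f$ span
the common kernel of the turnbacks. The sum of $\omega(\sigma)^2$ over the
sequences with $j$ plus signs is the coefficient of $x^j$ in
\[
\prod_{p=1}^n(1+s^{N-2p}x)=1+x+\dots+x^n,
\]
which is $1$. Hence the matrix
$\delta_{f(\sigma),f(\sigma')}\,\omega(\sigma)\omega(\sigma')$ kills turnbacks
on both sides and is the identity on their common kernel. It is therefore equal
to $p_n$.

Draw $G$ in the plane with right angles at the vertices, and with the two
halves of $e_0$ running vertically up and down to infinity. Since $p_n$ has
rank $N$, the trace of the network is $ND(k)$. In this trace, $e_0$ is treated
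like any other edge. For an edge $e$ with half-edges $h,h'$, read $f_h$ and
$f_{h'}$ looking away from their vertices. Let $T_h=-T_{h'}$ be the turning
along $e$ starting from $h$. As $f_h+f_{h'}$ is even and of absolute value less
than $2N$,
\[
\delta_{f_h+f_{h'},0}\,e^{i\kappa T_hf_h}=\frac1N\sum_{X_e}e^{i(X_hf_h+X_{h'}f_{h'})},
\qquad X_h=X_e+\tfrac12\kappa T_h .
\]
Here $X_e$ runs over $X_e^0+\frac\pi N\{0,\dots,n\}$, for any fixed real $X_e^0$.

For fixed $(X_e)$, the weight is now a product over the arcs. Let $h_2$ follow
$h_1$ counterclockwise at a vertex, and let $c$ be the corner between them. The
$p$-th arc of $c$, counted from the face, has position $p$ on $h_1$ and $N-p$
on $h_2$. It turns by $-\pi/2$ from $h_1$ to $h_2$. Its two orientations
contribute
\[
2\cos\Big(\frac{\pi p}N-\frac\pi2+\frac{\pi b_c}N\Big)=\{b_c+p\},\qquad
\frac{\pi b_c}N=X_{h_2}-X_{h_1}-\frac{\pi\kappa}2 .
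\]

Regard $b$ as a 1-cochain on the medial graph of $G$. Varying $(X_e)$ changes
$b$ by a coboundary. The total turning is $-2\pi$ around an inner face and $0$
along an outer face. So the sum of $b$ is $-(N+1)$ around each vertex and each
inner face of $G$, and $0$ around the outer faces. These sums are integers, so
we can choose the $X_e^0$ to make $b$ integral. Then $b\bmod N$ runs exactly
$N$ times through all cochains with these sums modulo $N$.

Write $b_c=\alpha_c+Nr_c$ with $0\le\alpha_c\le n$. The weight of $c$ vanishes
unless $\beta_c=n-a_c-\alpha_c\ge0$, in which case \eqref{refl} gives
\[
\prod_{p=1}^{a_c}\{b_c+p\}=(-1)^{a_cr_c}\frac N{\{\alpha_c\}!\,\{\beta_c\}!}.
\]
In a nonzero term, the sum of $\alpha$ at a vertex is at most $2n$ and is
congruent to $n$ modulo $N$, so it equals $n$. The total of $\alpha$ is thus
$tn$. Each of the $t$ inner faces has a sum congruent to $n$, hence at least
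$n$. This forces \eqref{state}. The power of $N$ in $D(k)$ is
$N^{-1}\cdot N^{-2t}\cdot N\cdot N^{4t}=N^{2t}$.

It remains to show that the parity of $\sum a_cr_c$ is constant. The sum of $r$
is $-2$ around vertices and inner faces and $0$ around outer faces. So $r$
differs from a fixed cochain $r^0$, independent of $k$, by an integral
coboundary. Adding the coboundary of an edge of $G$ changes $\sum a_cr_c$ by
$n+n\equiv0\pmod2$. Finally
$\sum a_cr^0_c\equiv-2\sum_vk_v+n\sum_{\text{ends}}r^0_c\pmod2$, which does not
depend on $k$.
\end{proof}

\subsection{Twists and crossing circles}

For $0\le j\le n$ let $\xi_j=\pi(j-n/2)/N$ and $y_j=4\cos^2\xi_j$. Define
entire functions on $\BC$ and on $\BC^t$ by
\begin{equation}
\label{Zdef}
Q_k(u)=\frac1{\{k\}!^2}\prod_{l=0}^{k-1}(4\cos^2u-y_l),\qquad
Z_N(u)=\sum_k|D(k)|\prod_vQ_{k_v}(u_v).
\end{equation}
Let $Z_N^0$ be the part of $Z_N$ in which all $k_v\le n/2$. Since
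$y_j=y_{n-j}$, we have $Q_k(\xi_j)=0$ for $k>n/2$.

\begin{proposition}
\label{prop.formula}
We have
\begin{align}
\label{Aformula}
|\Kas{A(\ve)}|&=N^t\,\bigg|\sum_{u\in\{\xi_0,\dots,\xi_n\}^t}Z^0_N(u)
\prod_ve^{iN\ve_vu_v^2/\pi}\bigg|,\\
\label{Lformula}
|\Kas{L(m)}|&=\Big(\frac{N^2}{2\pi}\Big)^t\,\bigg|\int Z_N(u)
\prod_v\frac{e^{iNm_vu_v^2/\pi}\sin2u_v}{\sin^2(Nu_v+\pi n/2)}\,du_v\bigg|,
\end{align}
where each $u_v$ runs from $-\pi/2$ to $\pi/2$ through the upper half-plane.
\end{proposition}

\begin{proof}
First take $s=e^{\pi i/\nu}$ with $\nu$ irrational and close to $N$. Define
$\{a\}$ accordingly, and put $\xi_j=\pi(j+\frac12)/\nu-\pi/2$. The algebra of
diagrams on four projectors is semisimple, with one idempotent for each color
$2j$ on the edge $e_v$, $0\le j\le n$. On that idempotent, $D_k$ acts by $0$ if
$j>k$, and otherwise by a ratio of theta networks
$\Theta(n,n,2j)/\Theta(k,k,2j)$. The formula for $\Theta$ in~\cite{KL} and the
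identity $y_l-y_j=\{l-j\}\{l+j+1\}$ show that in both cases the eigenvalue is
\[
\frac{\{k\}!^2}{\{n\}!^2}\prod_{l=k+1}^n(y_j-y_l).
\]
Let $g$ be holomorphic near $(0,4]$. By Newton interpolation, the element with
eigenvalues $g(y_j)$ equals
\begin{equation}
\label{newton}
\sum_{k=0}^nD_k\cdot\frac{\{n\}!^2}{\{k\}!^2}\cdot\frac1{2\pi i}\oint
\frac{g(y)\,dy}{\prod_{l=k}^n(y-y_l)} .
\end{equation}

Up to a phase independent of $j$, a half twist has eigenvalue
$(-1)^js^{j(j+1)}$, or equivalently $e^{i\nu\xi_j^2/\pi}$. This fixes which
handedness we call positive. The map $y=4\cos^2u$ sends the strip
$|\Re u|<\pi/2$ onto $\BC\setminus(-\infty,0]$, and $u^2$ is a holomorphic
function of $y$ there. So $m$ half twists are given by
$g=e^{i\nu mu^2/\pi}$. A crossing circle multiplies $g$ by the Chebyshev
polynomial $\pm\sin(2Nu)/\sin2u$. All terms in \eqref{newton} are continuous at
$\nu=N$, so we may now set $\nu=N$.

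We then have $\{n\}!=N$ and $\prod_{l=0}^n(y-y_l)=\pm4\sin^2(Nu+\pi n/2)$. A
path from $-\pi/2$ to $\pi/2$ in the upper half of the strip maps to a loop
around $(0,4]$. The coefficient of $D_k$ becomes
\[
\pm\frac{N^2}{2\pi i}\int_{-\pi/2}^{\pi/2}\frac{g\,Q_k(u)\sin2u}{\sin^2(Nu+\pi n/2)}\,du,
\]
with a sign independent of $k$. Together with Proposition~\ref{prop.sum}, this
gives \eqref{Lformula}.

With a crossing circle, the integrand is the odd function
$\pm2e^{iN\ve u^2/\pi}Q_k(u)\cot(Nu+\pi n/2)$. So the integral is half of the
integral over a closed loop around all the $\xi_j$, and the residue theorem
gives \eqref{Aformula}.
\end{proof}

\subsection{Proof of the main theorems}

The following lemma contains all that we need to know about $Z_N$.

\begin{lemma}
\label{lem.key}
Let $Z=Z_N^0$, or let $Z=Z_N$ and assume (a) or (b) of Theorem~\ref{thm.2}.
\begin{enumerate}[(1)]
\item There is a continuous function $\Omega:\BC^t\to\BR$ such that
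$|Z(u)|\le e^{N\Omega(u)/\pi+o(N)}$ uniformly on compact sets, and
$\Omega<V$ on $[-\pi/2,\pi/2]^t\setminus\{0\}$.
\item There are holomorphic functions $W$ and $a$ near $0$, with $W$ as in
Section~\ref{sub.filling} and $a(0)\ne0$, such that uniformly near $0$,
\[
Z(u)=N^{3(1-t)/2}e^{NW(u)/\pi}\big(a(u)+O(1/N)\big).
\]
\end{enumerate}
\end{lemma}

We prove it in Section~\ref{sec.key}, and deduce the theorems first.

\begin{proof}[Proof of Theorem~\ref{thm.1}]
By (1), the terms of \eqref{Aformula} outside a small neighborhood of $0$ are
exponentially smaller than $e^{NV/\pi}$. Inside it, use (2) and substitute
$u=z/\sqrt N$. We get a Riemann sum of mesh $\pi/\sqrt N$, which is dominated
by a Gaussian because of \eqref{Wprop}. Hence
\[
|\Kas{A(\ve)}|\sim N^{3/2}e^{NV/\pi}\,\frac{|a(0)|}{\pi^t}
\prod_v\Big|\int_\BR e^{(i\ve_v-\rho_v)z^2/\pi}dz\Big| .
\]
The integrals are nonzero, and the volume of the link is $2V$.
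\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.2}]
We choose a contour in \eqref{Lformula} on which $u^*$ dominates. Write
$c_v=c_v(u^*)$, which tends to $\rho_v$ as $\min|m_v|\to\infty$. By
\eqref{crit},
\[
g_v(z):=(im_v-c_v)z^2+2\pi iz=g_v(u_v^*)+(im_v-c_v)(z-u_v^*)^2 .
\]
Apply Taylor's formula to $W$ as a function of the squares $u_v^2$. It gives a
constant $C_0$, independent of $m$, such that for $u$ near $0$,
\begin{equation}
\label{sep}
\Re\big(\Phi(u)-\Phi(u^*)\big)\le\sum_vE_v(u_v),\qquad
E_v(z)=\Re\big(g_v(z)-g_v(u_v^*)\big)+C_0|z^2-u_v^{*2}|^2 .
\end{equation}
Fix $\epsilon>0$ with $100C_0\epsilon^2<1$, so small that \eqref{sep} and
Lemma~\ref{lem.key}(2) hold when all $|u_v|\le3\epsilon$. In what follows, all
$|m_v|$ are large in terms of $\epsilon$.

Suppose $m_v>0$. The line $u_v^*+e^{i\pi/4}\BR$ meets the real axis at a point
$z_v=-\pi/m_v+O(m_v^{-2})$. Let $\gamma_v$ be the path that follows the real
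axis from $-\pi/2$ to $z_v$, then this line until the real part is $\epsilon$,
then goes vertically down to $\epsilon$, and finally follows the real axis to
$\pi/2$. For $m_v<0$, use the mirror image of this construction under
$z\mapsto-\bar z$. The estimates are the same, so we write them for $m_v>0$.

\smallskip
\emph{The inner part.} We claim that $E_v<0$ on
$\gamma_v\cap\{|\Re z|\le\epsilon\}$, except at $u_v^*$.
\begin{itemize}
\item On the line, $\Re(g_v(z)-g_v(u^*_v))\le-\frac12m_v|z-u_v^*|^2$. Hence
$E_v(z)\le-\frac14m_v|z-u_v^*|^2$, and this stays true if $C_0$ is doubled.
\item On $[-\epsilon,z_v]$ we have $\Re(g_v(z)-g_v(z_v))=-\Re c_v\,(z^2-z_v^2)$,
and
\[
|z^2-u_v^{*2}|^2\le2\epsilon^2(z^2-z_v^2)+2|z_v^2-u_v^{*2}|^2 .
\]
So the claim follows from the previous estimate at $z_v$.
\item On the vertical segment, $\Re g_v(z)\le-\epsilon^2\Re c_v$ and
$C_0|z^2-u_v^{*2}|^2\le36C_0\epsilon^4$, while $g_v(u_v^*)=\pi iu_v^*$ is
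arbitrarily small.
\end{itemize}
Thus, on the part of $\prod\gamma_v$ where all $|\Re u_v|\le\epsilon$, the
function $\Re\Phi$ has a unique maximum at $u^*$, and it is nondegenerate.

\smallskip
\emph{The outer part.} Suppose that some $|\Re u_v|\ge\epsilon$. By
Lemma~\ref{lem.key}(1), there are $\delta,\eta>0$ independent of $m$ such that
$\Omega(u)\le V-2\delta$ whenever all $\Im u_v\le\eta$. On $\gamma_v$ the
quantity
\[
\Re(im_vz^2+2\pi iz)=-2\Im z\,(m_v\Re z+\pi)
\]
is at most $O(m_v^{-2})$. It tends to $-\infty$ with $m_v$, uniformly where
$\Im z\ge\eta$. As $\Omega$ is bounded on the contours, we get
$\Omega(u)+\sum_v\Re(im_vu_v^2+2\pi iu_v)\le V-\delta$ on the outer part. On
the other hand, $\Re\Phi(u^*)>V-\delta$ for large $|m_v|$.

\smallskip
Now fix $m$ and let $N\to\infty$. To avoid the poles, raise the points of
$\gamma_v$ below height $1/N$ to that height, and join the ends vertically to
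$\pm\pi/2$. This changes the exponents above by $o(1)$. On the new path,
$\sin^{-2}(Nz+\pi n/2)=O(|e^{2iNz}|)$. Near $u_v^*$, this kernel equals
$\pm4e^{2iNz}$ up to an exponentially small relative error. So the integral in
\eqref{Lformula} is asymptotic to
\[
\pm4^tN^{3(1-t)/2}\int e^{N\Phi(u)/\pi}\,a(u)\prod_v\sin2u_v\,du_v,
\]
taken over a neighborhood of $u^*$ in the product of the lines. The amplitude
does not vanish at $u^*$. The saddle point method gives
$|\Kas{L(m)}|\sim CN^{3/2}e^{N\Re\Phi(u^*)/\pi}$ with $C>0$, and
Lemma~\ref{lem.fill} identifies the exponent.
\end{proof}

\section{The state sum concentrates at the circle pattern}
\label{sec.key}

In this section we prove Lemma~\ref{lem.key}.

\subsection{The polytope of angles}

Multiply $\alpha_c,\beta_c$ and $k_v$ by $\pi/n$, keep the names
$\alpha_c,\beta_c$, and write $\theta_v=\pi k_v/n$. Set $\theta_c=\theta_v$ at
the ends of $v$ and $\theta_c=\pi-\theta_v$ at its sides. The states become the
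points with coordinates in $\frac\pi n\BZ$ of the polytope $\calA$ defined by
\begin{equation}
\label{poly}
\alpha_c,\beta_c\ge0,\qquad\alpha_c+\beta_c=\theta_c,\qquad
\sum_{c\in v}\alpha_c=\pi,\qquad
\sum_{c\in F}\alpha_c=\begin{cases}\pi,&F\text{ inner},\\0,&F\text{ outer}.\end{cases}
\end{equation}
These equations imply $\sum_{c\in v}\beta_c=\pi$. Some coordinates are
\emph{forced} to vanish. They are the $\alpha_c$ in the outer faces, and the
$\beta_c$ at the four corners of $v_0,v_1$ that do not touch $e_0$. Indeed, at
$v_0$ and at $v_1$, the two corners touching $e_0$ already have $\beta$-sum
$\pi$.

The polytope $\calA$ makes sense for any direction. Changing the direction at
$v$ only replaces the coordinate $\theta_v$ by $\pi-\theta_v$. A Kauffman
state, i.e., a matching of the vertices with the inner faces along corners,
always exists~\cite{Kau}. It gives a point $x^{\rm K}\in\calA$ with all
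coordinates in $\{0,\pi\}$.

Let $\Lambda(x)=-\int_0^x\log|2\sin r|\,dr$ be the Lobachevsky function. For
$x\in\calA$ and real $u$, put
\begin{equation}
\begin{gathered}
K(x)=\sum_c\big(\Lambda(\alpha_c)+\Lambda(\beta_c)\big),\qquad
\Psi(x,u)=K(x)+\sum_vh(\theta_v,u_v),\\
h(\theta,u)=2\Lambda(\theta)+\Lambda(\tfrac\pi2-\theta+u)+\Lambda(\tfrac\pi2-\theta-u),
\qquad p(\theta)=h(\theta,0).
\end{gathered}
\end{equation}
We have
\begin{equation}
\label{hder}
\frac{\partial h}{\partial\theta}=\log\frac{|\cos(\theta-u)\cos(\theta+u)|}{\sin^2\theta},
\qquad
\frac{\partial h}{\partial u}=\log\Big|\frac{\cos(\theta+u)}{\cos(\theta-u)}\Big| .
\end{equation}
The second derivative listed has the sign of $-\sin2\theta\sin2u$. Also
$h(\theta,\pm\pi/2)=0$. So for $|u|\le\pi/2$,
\begin{equation}
\label{hbound}
h(\theta,u)\le p(\theta)\quad(\theta\le\tfrac\pi2),\qquad
h(\theta,u)\le0\quad(\theta\ge\tfrac\pi2),
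\end{equation}
and the first inequality is strict if $0<\theta<\pi/2$ and $u\ne0$. On
$(0,\pi/2)$ we have $p>0$ and $p''<0$. Moreover $p(\pi-\theta)=-p(\theta)$.

Since $\sum_{c\in v}\Lambda(\pi-\theta_c)=0$, we can write
\begin{equation}
\label{Kconc}
K=\sum_c\big(\Lambda(\alpha_c)+\Lambda(\beta_c)+\Lambda(\pi-\alpha_c-\beta_c)\big).
\end{equation}
Each summand is the volume of an ideal tetrahedron. It is concave, with
negative definite Hessian where its three angles are positive~\cite{Ri}. So $K$
is concave on $\calA$.

\subsection{The geometric point}

Take the circle pattern of Section~\ref{sub.pattern}, and put the point of
tangency of $e_0$ at infinity. The discs of the outer faces and of $v_0,v_1$
become half-planes. All other discs are bounded. For $B_v$ with $u=0$, this
holds because, in the picture of Section~\ref{sub.pattern}, the other vertices
of $P$ lie in the rectangle and so outside $B_v$. For small $u$ it follows by
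continuity.

For a corner $c=(v,F)$, let $2\alpha_c$ and $2\beta_c$ be the central angles of
the arcs $\partial B_F\cap B_v$ and $\partial B_v\cap B_F$. A straight segment
has central angle $0$. At the four corners touching $e_0$, we set $\alpha_c=0$
and $\beta_c=\theta_c$ instead. The angle of the lens $B_v\cap B_F$ is
$\alpha_c+\beta_c=\theta_c$, and the arcs tile each circle. So we obtain a
point $x(u)\in\calA$, continuous in $u$, at which only the forced coordinates
vanish. In particular, it lies in the relative interior of $\calA$. Put
$x^0=x(0)$ and
$\calA_0=\{x\in\calA\mid\theta_v\le\pi/2\text{ for all }v\}$.

\begin{lemma}
\label{lem.geom}
For small $u\ge0$, the point $x(u)$ is critical for $\Psi(\cdot,u)$ on $\calA$.
The point $x^0$ is the unique maximum of $\Psi(\cdot,0)$ on $\calA_0$. It is
nondegenerate, and $\Psi(x^0,0)=V$.
\end{lemma}

\begin{proof}
Let $l_c$ be the distance between the two tips of the lens at $c$, and let
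$r_F,r_v$ be the radii of the bounded discs. Then $2\sin\alpha_c=l_c/r_F$ and
$2\sin\beta_c=l_c/r_v$ whenever the disc in question is bounded. The remaining
terms of $K$ add up to zero identically on $\calA$. The radii drop out of $dK$,
because $\sum_{c\in F}d\alpha_c=\sum_{c\in v}d\beta_c=0$. What remains is
\[
dK=-\sum_c\log l_c\,d\theta_c
=-\sum_v\log\frac{\prod_{\text{ends}}l_c}{\prod_{\text{sides}}l_c}\,d\theta_v,
\]
where the corners touching $e_0$ are omitted. The ratio is the modulus of a
cross-ratio, also at $v_0$ and $v_1$. So it equals \eqref{trap}, and $d\Psi=0$
by \eqref{hder}.

The function $\Psi(\cdot,0)$ is concave on $\calA_0$. A null vector of its
Hessian at $x^0$ has all $d\theta_v=0$, since $p''<0$. It then has
$d\alpha_c=d\beta_c=0$ at the corners with a forced coordinate, and by
\eqref{Kconc} at all the others. So $x^0$ is a nondegenerate maximum, and it is
unique.

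The plane over $\partial B_v$ cuts from $P$ an ideal pyramid over a rectangle,
of volume $p(\theta_v)$. These pyramids have disjoint interiors. The rest of
$P$ is the convex hull of the points of tangency that belong to the edges of
$G$. Cone it from infinity. The cone over a polygon inscribed in a circle, with
central angles $2\phi_i$, has volume $\sum\Lambda(\phi_i)$. This includes the
case of a bigon, where it is $0$. Summing over the bounded discs gives
$K(x^0)$. Hence $\Psi(x^0,0)=V$.
\end{proof}

\subsection{Change of direction}

The function $\widehat\Psi=K+\sum_v|p(\theta_v)|$ on $\calA$ does not depend on
the direction.

\begin{lemma}
\label{lem.direction}
Let $G$ be any shadow. Every maximum point of $\widehat\Psi$ is the point $x^0$
of a polyhedral direction on $G$. In particular, polyhedral directions exist,
and $\max\widehat\Psi$ is the largest of their volumes $\vol(P)$.
\end{lemma}

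\begin{proof}
Let $x$ be a maximum point, and move it a small fraction $r$ of the way to
$x^{\rm K}$. The concave function $K$ decreases by at most $O(r)$. So does each
$|p(\theta_v)|$, since it is smooth wherever it is positive. If some
$\theta_v=\pi/2$, then $|p(\theta_v)|$ increases by an amount of order
$r\log(1/r)$, a contradiction. So there is a direction for which all
$\theta_v<\pi/2$ at $x$. By Lemma~\ref{lem.geom}, it suffices to show that this
direction is polyhedral.

Otherwise, $\Gamma$ has a minimal cut with at most two edges, dual to a simple
closed curve. In a checkerboard coloring of $G$, the two sides of a vertex have
the same color. So the cut contains an even number of edges of $G$. Since $G$
is a shadow, it has no cut with two edges and no cut vertex. Hence the cut is
$\{e_v,e_w\}$, and the curve passes through $v$ and $w$ along their side
corners.

Consider the disc bounded by the curve that does not contain $e_0$, and let $j$
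be the number of vertices of $G$ in its interior. By Euler's formula, the disc
contains $j+1$ entire faces, and they are all inner. Their corners lie at these
$j$ vertices, or are the end corners of $v$ and $w$ that point into the disc.
Summing $\alpha$ over these faces gives
$(j+1)\pi\le j\pi+\theta_v+\theta_w$. This contradicts
$\theta_v,\theta_w<\pi/2$.
\end{proof}

\begin{lemma}
\label{lem.max}
The point $(x^0,0)$ is the unique maximum of $\Psi$ on
$\calA_0\times[-\pi/2,\pi/2]^t$. Under (a) or (b) of Theorem~\ref{thm.2}, the
same holds with $\calA$ in place of $\calA_0$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{hbound} and Lemma~\ref{lem.geom}. For the
second, let $x\in\calA$ have $\theta_w>\pi/2$ for some $w$. We must show that
$\Psi(x,u)<V$.

Under (a), we have $\max\widehat\Psi=V$, and \eqref{hbound} gives
$\Psi(x,u)\le\widehat\Psi(x)-|p(\theta_w)|$. If $\theta_w<\pi$, then
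$|p(\theta_w)|>0$. If $\theta_w=\pi$, then $\widehat\Psi(x)<V$ by
Lemma~\ref{lem.direction}.

Under (b), let $T_v$ be the affine function tangent to $p$ at
$\theta_v^0=\arctan\rho_v$. Since $K$ is concave and $x^0$ is critical for
$\Psi(\cdot,0)$,
\[
\Psi(x,u)\le V+\sum_v\big(h(\theta_v,u_v)-T_v(\theta_v)\big).
\]
We have $T_v\ge p$ on $[0,\pi/2]$ and $T_v(\pi/2)>0$. The value
$T_v(\pi)=p(\theta_v^0)-2(\pi-\theta_v^0)\log\rho_v$ is a decreasing function
of $\rho_v$. At $\rho_v=3/2$ it is $1.7529\ldots-1.7506\ldots>0$. So $T_v>0$ on
$[\pi/2,\pi]$. By \eqref{hbound}, all the summands are nonpositive and the one
at $w$ is negative.
\end{proof}

\subsection{Proof of Lemma~\ref{lem.key}}

Let $\calA'=\calA_0$ if $Z=Z_N^0$, and $\calA'=\calA$ if $Z=Z_N$. By
Proposition~\ref{prop.sum}, $Z$ is a sum over the polynomially many states in
$\calA'$.

\smallskip
(1) We have $1/\{j\}!=\exp(\frac N\pi\Lambda(\pi j/n)+o(N))$ uniformly in $j$.
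Comparing a Riemann sum with its integral, after truncating the logarithm from
below, gives
\[
|Q_k(u)|\le\exp\Big(\frac N\pi\tilde h(\pi k/n,u)+o(N)\Big),\qquad
\tilde h(\theta,u)=2\Lambda(\theta)+\int_0^\theta\log|4\cos^2u-4\sin^2\phi|\,d\phi,
\]
uniformly for $u$ in compact sets. The function $\tilde h$ is continuous on
$[0,\pi]\times\BC$, and it equals $h$ for real $u$. By Lemma~\ref{lem.max}, we
can take $\Omega(u)=\max_{x\in\calA'}\big(K(x)+\sum_v\tilde h(\theta_v,u_v)\big)$.

\smallskip
(2) For $0<\Re z<\pi$, let
\[
S_N(z)=N^{-1/2}\exp\int_0^\infty\Big(\frac{N(\pi-2z)}{2\pi^2r}
-\frac{\sinh((\pi-2z)r)}{2\sinh(\pi r)\sinh(\pi r/N)}\Big)\frac{dr}r .
\]
This is a form of Faddeev's quantum dilogarithm. It has the standard properties
(cf.~\cite{K97,Oh})
\begin{gather*}
S_N(z-\tfrac\pi{2N})=2\sin z\;S_N(z+\tfrac\pi{2N}),\qquad S_N(z)S_N(\pi-z)=1/N,\\
S_N(z)=N^{-1/2}e^{N\Lambda(z)/\pi}\big(1+O(1/N)\big).
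\end{gather*}
The last one holds uniformly on compact sets, with $\Lambda$ continued
analytically from $(0,\pi)$. The first two give
$1/\{j\}!=S_N(\pi(j+\frac12)/N)$ and
\[
Q_k(u)=\frac N{\{k\}!^2}\,S_N\Big(\frac\pi2-\frac{\pi k}N+u\Big)
S_N\Big(\frac\pi2-\frac{\pi k}N-u\Big),
\]
as long as the arguments lie in the strip.

Let $f$ be the number of corners in the outer faces. Each state has $8t-f-4$
factorials that are not forced to be $\{0\}!$. So, near $(x^0,0)$, the summand
of $Z(u)$ is the restriction of a holomorphic function
\begin{equation}
\label{local}
N^{2-3t+f/2}e^{N\Psi(x,u)/\pi}\big(b(x,u)+O(1/N)\big),\qquad b(x^0,0)\ne0 .
\end{equation}

Next we compute $d=\dim\calA$. The dual graph of $\Gamma$ is 3-connected, so it
stays connected when the two outer faces are removed. Hence the bipartite graph
of vertices and inner faces, joined by corners, is connected. The $2t$ sum
conditions on the $4t-f$ free angles $\alpha_c$ therefore have rank $2t-1$. The
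angles $\theta_{v_0},\theta_{v_1}$ are determined by $\alpha$, and the other
$t-2$ are free. Thus $d=3t-1-f$.

Choose affine coordinates on $\calA$, with origin $x^{\rm K}$, in which the
states are the points of $\frac\pi n\BZ^d$. Take a small box around $x^0$, and
adjust it by $O(1/N)$ so that its faces lie halfway between lattice planes. By
Lemma~\ref{lem.max} and the bounds in (1), the states outside the box
contribute $O(e^{N(V-\delta)/\pi})$, for some $\delta>0$ and all small complex
$u$.

Inside the box, apply in each coordinate the residue formula
\[
\frac\pi n\sum_{z\in[z_0,z_1]\cap\frac\pi n\BZ}g(z)=\int_{z_0}^{z_1}g\,dz
+\sum_\pm\int_{C_\pm}\frac{e^{\pm2inz}}{1-e^{\pm2inz}}\,g\,dz,
\]
where $C_\pm$ is the rectangular path from $z_0$ to $z_1$ at height $\pm\eta$.
Since $\Psi(\cdot,0)$ is real at real points,
$\Re\Psi(x,u)\le\Psi(\Re x,0)+O(\eta^2+|u|)$. On the horizontal part of $C_\pm$
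the kernel is $O(e^{-2n\eta})$. On the vertical parts it is bounded, and
$\Re x$ lies on the boundary of the box. Fix a small $\eta$, and then take $u$
small. After decreasing $\delta$, every term that involves some $C_\pm$ is
$O(e^{N(V-\delta)/\pi})$.

We are left with $(n/\pi)^d$ times the integral of \eqref{local} over the box.
For $u=0$ its phase has a nondegenerate maximum at $x^0$. The saddle point
method with a holomorphic parameter gives the asserted form of $Z(u)$, with the
power
\[
2-3t+\frac f2+\frac d2=\frac32(1-t).
\]
Here $W(u)$ is the value of $\Psi(\cdot,u)$ at its unique critical point near
$x^0$.

The function $W$ is even in each $u_v$, because $\Psi$ is. Since
$h(\theta,u)=p(\theta)-u^2\tan\theta+O(u^4)$, Lemma~\ref{lem.geom} gives the
expansion in \eqref{Wprop}. For small $u\in(0,\infty)^t$ the critical point is
$x(u)$. Hence $\partial W/\partial u_v=\partial h/\partial u=-\ell_v$ by
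\eqref{hder} and \eqref{length}. \qed

\section{Examples and computations}
\label{sec.ex}

\subsection{Two twist regions}

Let $\Gamma$ be the tetrahedron, so that $t=2$. There is one state if
$k_1=k_2$ and none otherwise, and $|D(k,k)|=1$. The link $A(0)$ is the
Borromean rings, and \eqref{Aformula} becomes
\[
|\Kas{A(0)}|=N^4\sum_{k\le n/2}\frac1{\{k\}!^4}
\bigg(\sum_{j=k}^{n-k}\frac1{\{j-k\}!\,\{n-j-k\}!}\bigg)^2 .
\]
For $N=2$ this is $16$, the determinant of the link.

The knot $L(2,-2)$ is $4_1$. For $N=3$ and $\zeta=e^{2\pi i/3}$, formula
\eqref{newton} expands two half twists as
\[
\zeta D_2+(1-\zeta)D_1+3\zeta^2D_0 .
\]
The opposite twists have the complex conjugate coefficients. This gives the
known value $\langle4_1\rangle_3=1+3+9=13$.

\subsection{Pretzel links}
\label{sub.pretzel}

For the pretzel links with $t\ge3$ columns, $\Gamma$ is the prism over a
$t$-gon and the $e_v$ are its vertical edges. The circle pattern is a ring of
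$t$ equal discs between two concentric circles, whose radii have ratio
$(1+\sin\frac\pi t)/(1-\sin\frac\pi t)$. These two circles bound the end discs
of every $v$. Their inversive distance is
$(1+\sin^2\frac\pi t)/\cos^2\frac\pi t$. In the strip picture of
Section~\ref{sub.pattern} the same distance is $2\rho_v^2-1$. Hence
\[
\rho_v=\frac1{\cos(\pi/t)} .
\]
For $t\ge4$ this is at most $\sqrt2$, so condition (b) holds. For $t=3$
condition (a) holds, because the triangular prism is the only simple polyhedron
with six vertices. This proves Corollary~\ref{cor.1}(2).

\end{document}
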